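\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\s{\sigma}
\def\t{\tau}
\def\l{\lambda}
\def\i{^{-1}}
\def\<{\langle}
\def\>{\rangle}
\def\tl{\triangleleft}
\def\tr{\triangleright}
\def\FL{\mathcal{FL}}
\def\CA{\mathcal A}
\def\CE{\mathcal E}
\def\CN{\mathcal N}
\def\DL{\mathrm{DL}}
\def\bDL{\overline{\mathrm{DL}}}
\def\kk{\mathbf k}
\def\bo{\mathbf o}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{On the simple connectedness of affine Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
He and Zhou determined the connected components of the affine Deligne-Lusztig varieties $X(\mu,b)_K$ for basic $b$, and Gleason, Lim and Xu treated all Hodge-Newton irreducible pairs $(\mu,b)$ over $p$-adic fields. We decide when these components are simply connected, for any reductive group over any non-archimedean local field. They are simply connected at every parahoric level if and only if $(\mu,b)$ avoids an explicit list, which involves unitary groups, quaternionic forms of types $C$ and $D$, and inner forms of $E_6$. The proof rests on a second result, which has no exceptions: for arbitrary $\mu$, $b$ and $K$, every connected component has a contractible Berkovich space.
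\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Fix a connected reductive group $G$ over a non-archimedean local field $F$ of any characteristic. Write $\breve F$ for the completed maximal unramified extension, $\kk$ for its residue field, of characteristic $p$, and $\s$ for the Frobenius. A conjugacy class of cocharacters $\mu$, an element $b\in G(\breve F)$ and a $\s$-stable parahoric subgroup $\breve K$ give rise to
$$X(\mu,b)_K=\{g\in G(\breve F)/\breve K;\ g\i b\s(g)\in \breve K\Adm(\mu)\breve K\}.$$
We regard it as a perfect scheme over $\kk$. It is the group-theoretic model for the reduced locus of a Rapoport-Zink space, and it is nonempty exactly when $[b]\in B(G,\mu)$ \cite{He2}.

He and Zhou \cite{HZ} proved that the Kottwitz map identifies $\pi_0(X(\mu,b)_K)$ with $\pi_1(G)_{\Gamma_0}^\s$ if $b$ is basic and $\mu$ is essentially noncentral. Hyperspecial level had been treated by Viehmann \cite{Vi}, Chen, Kisin and Viehmann \cite{CKV} and Nie \cite{Ni1}. The theorem was extended to Hodge-Newton irreducible pairs by Nie \cite{Ni2} for unramified groups, and by Gleason, Lim and Xu \cite{GLX} for all $p$-adic groups.

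\subsection{} In this paper we pass from $\pi_0$ to $\pi_1$. A \emph{covering} is an \'etale morphism that satisfies the valuative criterion of properness. A connected scheme is \emph{simply connected} if all its coverings are constant, i.e., if its pro-\'etale fundamental group \cite{BS} is trivial. The components of $X(\mu,b)_K$ need not be simply connected: for $GU(1,2)$ at hyperspecial level they are unions of Fermat curves \cite{Vo} (see \cite{Mu} for $GU(1,n-1)$). We show that Fermat curves are the only source of coverings, and we find out when they contribute.

Let $\Sigma$ be the reduced root system of the affine Weyl group of $G_{\breve F}$, and $\s_0$ the L-action of $\s$. We identify $\mu$ with the associated dominant translation, and write $\mu^\diamond$ for its $\s_0$-average. Let $\nu$ be the dominant Newton point of $[b]\in B(G,\mu)$ and write $\mu^\diamond-\nu=\sum_i c_i\alpha_i^\vee$. The pair $(\mu,b)$ is \emph{Hodge-Newton irreducible} if all $c_i>0$. For a $\s_0$-orbit $\bo$ of simple roots put $c_\bo=\sum_{i\in\bo}c_i$.

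Consider the Dynkin diagram of the simple roots orthogonal to $\nu$. Each $F$-simple factor of the adjoint group of $J_b$ corresponds to the union $D$ of a $\s_0$-orbit of its connected components. A parahoric subgroup is of \emph{Fermat type} if the adjoint group of its reductive quotient is a Weil restriction of $PU_3$. We say that $D$ is of Fermat type if the corresponding factor has such a parahoric subgroup. We call $(\mu,b)$ \emph{exceptional} if some $D$ of Fermat type satisfies one of the following conditions.
\begin{itemize}
\item[(E1)] $D$ is a union of type $A$ components of $\Sigma$, and the restriction of $\mu$ to $D$ is the fundamental coweight of a single end node.
\item[(E2)] $\mu$ is orthogonal to $D$, and every orbit $\bo\not\subset D$ adjacent to $D$ either has $c_\bo<1$, or has $c_\bo=1$ and lies in type $A$ components of $\Sigma$.
\end{itemize}

\begin{theorem}\label{main}
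Let $(\mu,b)$ be Hodge-Newton irreducible. The following are equivalent.

(1) For every $\breve K$, the connected components of $X(\mu,b)_K$ are simply connected.

(2) This holds for the Iwahori subgroup.

(3) The pair $(\mu,b)$ is not exceptional.
\end{theorem}

We will see that the simple factor responsible for an exceptional pair belongs to one of three families. Each of them occurs:
\begin{itemize}
\item quasi-split unitary groups that split over $\breve F$ (up to Weil restriction), e.g.\ in signature $(2,5)$ with $\nu=(\frac14,\frac14,0,0,0,-\frac14,-\frac14)$;
\item types $C_n$ and $D_n$ with $n$ even, where Frobenius reverses the affine Dynkin diagram, e.g.\ $C_4$ with $\mu=(1,0,0,0)$ and $\nu=(\frac12,0,0,0)$;
\item nonsplit inner forms of $E_6$, e.g.\ with $\mu=\omega_1^\vee$ and $\nu=\frac34\omega_1^\vee$.
\end{itemize}
In particular there are no exceptions for residually split groups.

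In the setting of \cite{HZ} we obtain the answer at each individual level.

\begin{theorem}\label{basic}
Let $G_{\rm ad}$ be $F$-simple, $\mu$ noncentral and $[b]\in B(G,\mu)$ basic. The components of $X(\mu,b)_K$ fail to be simply connected if and only if all of the following hold: $\Sigma=A_{n-1}^d$ with $n\ge3$ and $\s_0^d$ acts nontrivially on it; $\mu_{\rm ad}$ is the fundamental coweight of a single end node; and $\breve K$ fixes a $\s$-stable special vertex.
\end{theorem}

For exceptional pairs with $b$ nonbasic we do not determine at which larger levels the fundamental group survives. Nor do we compute the group when it is nontrivial.

\subsection{} Our second main result concerns the way in which the strata are glued. Let $X^{\rm an}$ denote the Berkovich space of $X$ over the trivially valued field $\kk$. For a variety with simple normal crossings it has the homotopy type of the dual complex.

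\begin{theorem}\label{contr}
For all $\mu$, $b$ and $\breve K$, every connected component of $X(\mu,b)_K^{\rm an}$ is contractible. The same is true of $X_{\le w}(b)^{\rm an}$ for every element $w$ of the Iwahori-Weyl group.
\end{theorem}

For basic $b$, this reflects the contractibility of the building of $J_b$. The difficulty lies in the nonbasic case, where there are many straight elements and no such model is given in advance.

\subsection{} The proofs use the following ingredients.
\begin{itemize}
\item A version for closed strata of the reduction method of \cite{DL} and \cite{He1}. It follows the conjugation in the $0$-Hecke monoid studied by He and Nie \cite{HN2}, and reduces us to a union of pieces which are equivalent to classical Deligne-Lusztig varieties (\S\ref{s3}).
\item A discrete flow on the apartment, truncated so that it terminates. It contracts the poset of pieces (\S\ref{s4}). Here we use a convexity property of admissible sets (\S\ref{s2}) and the subword complexes of Knutson and Miller \cite{KM}.
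\item Lusztig's results on Coxeter varieties \cite{Lu1}. Together with an equivariant form of the contraction, they reduce Theorem \ref{main} to a question on admissible sets (\S\ref{s5}), which is answered in \S\ref{s6} and \S\ref{s7}.
\end{itemize}

\section{Preliminaries}

\subsection{}\label{dem} Let $W=W_a\rtimes\Omega$ be the Iwahori-Weyl group over $\breve F$. It acts on an apartment $V$ of the reduced building. Fix a $\s$-stable alcove $\mathfrak a$, with Iwahori subgroup $I$ and simple reflections $S$. Let $\FL$ be the perfect affine flag variety. We view $W$ as a subset of $\FL$ and write $\delta(g,h)\in W$ for the relative position. If $L\subset S$ generates a finite group $W_L$, with longest element $w_L$, the fibers of $\pi_L:\FL\to\FL_L$ are called \emph{$L$-residues}.

An \emph{ideal} is a finite subset of $W$ closed downwards in the Bruhat order, such as $[\le w]$ or $[<w]$. Products of ideals are ideals. We call $y$ a \emph{prefix} of $z$ if $\ell(z)=\ell(y)+\ell(y\i z)$. The stabilizer of $z$ in $I$ fixes all prefixes of $z$. Put
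$$y*w=\max y[\le w],\qquad z\tl w=\min z[\le w],\qquad w\tr z=\min\,[\le w]z .$$
The operations $\tl$ and $\tr$ are order-preserving actions of the monoid $(W,*)$, the element $z\tl w$ is a prefix of $z$, and
$$z\le y*w\iff z\tl w\i\le y\iff y\i\tr z\le w .$$

\subsection{}\label{adm} Let $\Adm(\l)$ be the ideal generated by the conjugates of a translation $t^\l$. We use the following facts for dominant $\l,\l'$. They depend only on the root datum.

(a) $\Adm(\l)\Adm(\l')=\Adm(\l+\l')$ and $\s\Adm(\l)=\Adm(\s_0\l)$ \cite[\S5]{He2}. If $\l'-\l$ is a sum of positive coroots, then $\Adm(\l)\subset\Adm(\l')$.

(b) If $w\in\Adm(\l)$ and $e\in\bar{\mathfrak a}$, then $we-e$ lies in the convex hull of the conjugates of $\l$ \cite{KR}.

(c) A straight $\s$-conjugacy class with the Kottwitz point of $t^\l$ and with Newton point $\le\l^\diamond$ has a straight element in $\Adm(\l)$ \cite[Proposition 4.1]{He2}.

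Here and below, straight means $\s$-straight.

\subsection{}\label{J} We may assume that $b=\dot x$ with $x$ straight. Put $\phi=b\s$ and $\t=\Ad(b)\circ\s$. Thus $\phi(y)=x\s(y)$ for $y\in W$. For a finite set $C\subset W$ put
$$X_C=\{g\in\FL;\ \delta(g,\phi g)\in C\}.$$
If $C$ is an ideal, this is closed in $\FL$ and locally of perfectly finite type \cite{HV}.

Choose the positive roots so that the Newton point $\nu$ of $x$ is dominant. Let $M\subset G(\breve F)$ be its centralizer, $I_M=I\cap M$, and $W_M=W_{M,a}\rtimes\Omega_M$. The set $W^M$ of those $y\in W$ that are fixed by $I_M$ represents $W_{M,a}\backslash W$ and is closed under taking prefixes. Let $J=M^\t$ be the $\s$-centralizer, $I_J=I_M^\t$, and $H$ the group of $F$-points of the simply connected cover of the derived group of $J$. The \emph{type} of a parahoric subgroup of $H$ is a $\t$-stable set of simple reflections of $W_{M,a}$, and its \emph{rank} is the number of orbits in this set.

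We recall from \cite[\S5]{HZ} that $\t(I_M)=I_M$, so that $\phi(W^M)=W^M$, and that $J=I_JW_M^\t I_J=H\Omega_M^\t I_J$. For straight $x'$, the scheme $X_{x'}$ is empty unless $x'=y\i\phi(y)$ for some $y\in W$, in which case it is the discrete set $Jy$. As $x'$ is straight, $M\cap yIy\i$ is $\t$-stable, so the $W_{M,a}$-part of $y$ is fixed by $\t$. Hence

(a) we may take $y\in W^M$, and $X_{x'}\subset I_JW\cap HW^M$.

\subsection{}\label{std} An element $vx'$ is \emph{standard} if $x'$ is straight, $v\in W_L$ with $W_L$ finite, $x'$ is minimal in $W_Lx'$, the map $\t'=\Ad(x')\circ\s$ preserves $L$, and the support of $v$ meets every $\t'$-orbit in $L$. By \cite{HN1} (see \cite[Theorem 2.3]{He1}), every element can be brought to a standard element, of minimal length in its $\s$-conjugacy class, by steps $w\mapsto sw\s(s)$ with $s\in S$ that do not increase the length.

\subsection{}\label{equiv} Coverings are the same as \'etale sheaves of sets with bijective specialization maps \cite[\S7.3]{BS}. We call a morphism an \emph{equivalence} if it induces an equivalence of the categories of coverings and a homotopy equivalence of Berkovich spaces. Equivalences satisfy two out of three, and include universal homeomorphisms.

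Our Berkovich spaces are locally contractible \cite{HL} and embed locally in Euclidean spaces \cite{HLP}. So they are absolute neighborhood retracts, and closed immersions induce cofibrations. Since \'etale sheaves glue along closed covers, we get:

(a) If $Z,Z'$ are closed and $Z\cap Z'\to Z'$ is an equivalence, then so is $Z\to Z\cup Z'$.

A smooth connected projective $\kk$-variety has a contractible Berkovich space over every complete extension of $\kk$ (\cite{Be}, \cite{Th}). A proper surjection of such retracts with contractible fibers is a homotopy equivalence \cite{La}. Flag varieties are simply connected. With proper base change this gives:

(b) A proper morphism is an equivalence if each of its fibers is, up to universal homeomorphism, a point or a split flag variety.

\section{A property of the admissible set}\label{s2}

We call an ideal $C$ \emph{gated} if $zC\i$ has a least element $z\tl C\i$ for every $z\in W$. This element is then a prefix of $z$ and is monotone in $z$. The ideals $[\le w]$ are gated, and so are products of gated ideals. For other respects in which admissible sets resemble Bruhat intervals, see \cite{HSY}.

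\begin{proposition}\label{gated}
The ideal $C=\Adm(\l)$ is gated.
\end{proposition}

\begin{proof}
We must show that $m(z)=\{y;\ z\in[\le y]C\}$ has a least element. We have $m(s\tr z)=\{y;\ s*y\in m(z)\}$. So if $y_0$ is least in $m(z)$, then $s\tr y_0$ is least in $m(s\tr z)$. We may therefore replace $z$ by $az$ whenever the lengths add.

Let $W_0\subset W_a$ be the stabilizer of a special vertex of $\mathfrak a$, with longest element $w_0$. Let $\mathcal C$ be the Weyl chamber at this vertex that contains $\mathfrak a$, and take $\l$ dominant for $\mathcal C$. Pick $e\in\mathfrak a$ and $e'\in z\mathfrak a$. Choose $a\in W_a$ such that $a\mathfrak a\subset\mathcal C$ and $ae'-ae$ is dominant for $\mathcal C$. Then $z'=az$ and $t^\l z'$ are length-additive products, and both are minimal in their cosets under left multiplication by $W_0$. We claim that $z'$ is least in $m(t^\l z')$. It clearly lies in this set.

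Since $st^{\l'}=t^{s\l'}s$, we have $\{1,s\}C=C\{1,s\}$, and hence $[\le y]C=C[\le y]$. Also $C\subset[\le w_0*t^\l]$. So $y\in m(t^\l z')$ implies $t^\l z'\le w_0*t^\l*y$, that is, $y\ge t^{-\l}\tr(w_0\tr t^\l z')=z'$.
\end{proof}

\section{First reduction theorem}\label{s3}

\subsection{}\label{moves} We start with the basic geometric step.

\begin{lemma}\label{line}
Let $C$ be an ideal and $s\in S$ with $sC=C$ or $C\s(s)=C$. Put $C'=\{1,s\}C\{1,\s(s)\}$. Then $X_C\to X_{C'}$ is an equivalence. So is the map of fixed loci $X_C^U\to X_{C'}^U$ for any pro-$p$ subgroup $U$ of $H$.
\end{lemma}

\begin{proof}
The scheme $X_{C'}$ is a union of $s$-residues, which are projective lines. Let $R$ be one of them. For a fixed point $g_0$ and a line $R'$ of this kind, the function $\delta(g_0,-)$ on $R'$ is constant except at one point, where it is smaller. If $sC=C$, then $X_C\cap R=\{g\in R;\ \delta(g_0,\phi g)\in C\}$ for any $g_0\in R$. This set is nonempty, so it is a point or all of $R$. The other case is symmetric. Now apply \S\ref{equiv}(b) to the maps from $X_C$ and $X_{C'}$ to $\pi_s(X_{C'})$. For the last statement, note that a finite $p$-group acting on a projective line in characteristic $p$ fixes one point or every point.
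\end{proof}

If $su<u$ or $u\s(s)<u$, we call the passage between $u$ and $u'=s*u*\s(s)$ a \emph{move}. It induces an equivalence $X_{\le u}\to X_{\le u'}$. Let $\sim$ be the equivalence relation generated by moves. Then $a*z\sim z*\s(a)$ for $a\in W_a$. By \S\ref{std} and induction on the length,

(a) every $w$ is related by moves to a standard element of length $\le\ell(w)$ which has minimal length in its class.

Put $\gamma(w)=\lim\frac1n\ell(w*\s(w)*\cdots*\s^{n-1}(w))$. (This quantity is related to the generic Newton point \cite{He3}, but we do not use that.) It is monotone in $w$ and invariant under moves. Since $\ell(\delta(g,\phi^ng))-n\ell(x)$ is bounded for each $g$, we have $\gamma(w)\ge\ell(x)$ whenever $X_w\ne\emptyset$. Put
$$\CA=\{w\in W;\ \gamma(w)\le\ell(x)\}.$$
We write $\DL_v$ for a classical Deligne-Lusztig variety and $\bDL_v$ for its closure.

\begin{lemma}\label{standard}
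Let $u=vx'$ be standard. If $u\notin\CA$, then $X_u=\emptyset$. If $u\in\CA$, the connected components of $X_{\le u}$ are its intersections with the $L$-residues that meet $X_{x'}$. Such a residue is the flag variety of the reductive quotient of its stabilizer in $H$, which is parahoric, and the intersection is $\bDL_v$. Moreover, $\bDL_v^{\rm an}$ is contractible.
\end{lemma}

\begin{proof}
By Lang's theorem, $X_{W_Lx'}$ is the disjoint union of the $L$-residues through the discrete set $X_{x'}$, and $X_{v'x'}$ meets each of them in $\DL_{v'}$ \cite[Lemma 3.2 and Theorem 4.8]{He1}. As $\gamma(u)=\ell(x')$, the first claim follows.

Let $u\in\CA$. The ideal $B=[\le w_Lx']\setminus W_Lx'$ equals $W_L[<x']$, and $BW_{\s(L)}=B$. So $B\s(B)\cdots\s^{n-1}(B)=W_L[<x']\cdots\s^{n-1}[<x']$. Thus $\gamma<\ell(x')\le\ell(x)$ on $B$, and $X_B=\emptyset$. Since $\DL_v$ is irreducible \cite{BR1}, we obtain the components. For $y\in W^M\cap X_{x'}$, the reflections in $yLy\i$ are permuted by $\t$, so their roots are orthogonal to $\nu$. They are therefore simple reflections of $W_{M,a}$. This gives the stabilizers.

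Let $v=s_1\cdots s_n$ be reduced. Consider the variety of chains of flags $g_0,\dots,g_i$ with $\delta(g_{j-1},g_j)\le s_j$ and $\delta(g_i,\t'g_0)\le s_{i+1}\cdots s_n$. Forgetting the last flag has points and lines as fibers. For $i=0$ we get $\bDL_v$, and for $i=n$ a smooth projective variety \cite[\S9]{DL}. Now use \S\ref{equiv}.
\end{proof}

\subsection{}\label{pieces} A \emph{piece} is a pair $(u,Z)$, where $u\in\CA$ and $Z$ is a connected component of $X_{\le u}$. Its \emph{height} is $\ell(u)-\ell(x)$. We put $(u,Z)\le(u',Z')$ if $u\le u'$ and $Z\subset Z'$. Let $\CN(C)$ be the poset of pieces with $u\in C$. We identify posets with their order complexes.

Moves act on pieces. So every piece is projective, has a contractible Berkovich space, and has as its stabilizer in $H$ a parahoric subgroup of rank at most its height. Smaller pieces can be transported along a move $(u,Z)\le(u',Z')$:

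(a) Any $(u_1',Z_1')\le(u',Z')$ is related, by moves below $(u',Z')$, to some $(u_1,Z_1)\le(u,Z)$. Either $u_1=u_1'$, or $u_1=su_1'\s(s)$ has the same length as $u_1'$, or $su_1'\s(s)<u_1<u_1'$.

Indeed, suppose that $u'=su$ and $u_1'\not\le u$. Then $su_1'<u_1'$ and $su_1'\le u$, and we take $u_1=(su_1')*\s(s)$. The case $u'=u\s(s)$ is symmetric.

\begin{theorem}\label{red1}
For every ideal $C$, the map $X_{C\cap\CA}\to X_C$ is an equivalence, and $X_C^{\rm an}$ is homotopy equivalent to $\CN(C)$.
\end{theorem}

\begin{proof}
Call $w$ negligible if $X_{<w}\to X_{\le w}$ is an equivalence. Let $m=sz\s(s)$ with $\ell(m)=\ell(z)+2$. We show:

(b) $sz$ is negligible if and only if $z\s(s)$ is, and in this case $m$ is negligible.

Put $B=\{1,s\}[<z]$, $B'=B\{1,\s(s)\}$ and $B''=B'\cup\{z\}=[\le m]\setminus\{sz,z\s(s),m\}$. Then $[<sz]\cap B'=B$ and $[<sz]\cup B'=B''$. By Lemma \ref{line} and \S\ref{equiv}(a), the maps $X_{<sz}\to X_{B''}$ and $X_{\le sz}\to X_{\le m}$ are equivalences. So $sz$ is negligible if and only if $X_{B''}\to X_{\le m}$ is an equivalence. The same holds for $z\s(s)$. In that case $X_{B''}\to X_{<m}$ is an equivalence too, by \S\ref{equiv}(a). This proves (b).

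Since $m\sim sz\sim z\s(s)$, it follows from (b), \S\ref{std} and Lemma \ref{standard}, by induction on the length, that every $w\notin\CA$ is negligible. Removing maximal elements one at a time gives the first assertion. Finally, $X_{C\cap\CA}^{\rm an}$ is the colimit of the spaces $X_{\le u}^{\rm an}$. It is a homotopy colimit, because the maps $X_{<u}^{\rm an}\to X_{\le u}^{\rm an}$ are cofibrations. Contracting the pieces gives $\CN(C)$.
\end{proof}

\section{Contractibility of the connected components}\label{s4}

\subsection{} Let $W^+$ be the set of $y\in W$ with $\ell(\phi^ky)=\ell(y)+k\ell(x)$ for all $k\ge0$. It is stable under $\phi$ and under taking prefixes. On $W^+$ we have $\phi y=x*\s(y)$, so $\phi$ is monotone there. For any $y$, the sequence $\ell(\phi^ky)-k\ell(x)$ is nonincreasing and bounded below. Hence $\phi^ky\in W^+$ for $k\gg0$.

For $g=iz\in\FL$ with $i\in I$ and $z\in W$, put $\ell(g)=\ell(z)$ and $g\tl w=i(z\tl w)$. This is well defined by \S\ref{dem}. Set
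$$\Phi_u(g)=\phi(g)\tl u\i .$$
This map is $I_J$-equivariant, preserves $W^+$ and is monotone on it. Its fixed points lie in $X_{\le u}$. Let $y\in W^+$ satisfy $\Phi_uy\le y$, as it does if $y\in X_{\le u}$. Then the iterates $\Phi_u^ny$ decrease to a fixed point $\rho_u(y)$. Put $\rho_u(iy)=i\rho_u(y)$ for $i\in I_J$. If $u\le u'$, then $\rho_{u'}y\le\rho_uy\le y$, whence $\rho_{u'}\rho_uy=\rho_{u'}y$. For gated $C$ we define $\Phi_C$ and $\rho_C$ in the same way.

Let $\CE(C)$ be the poset of pairs $(u,g)\in C\times I_JW^+$ with $\Phi_ug=g$, where $(u,g)\le(u',g')$ if $u\le u'$ and $g'=\rho_{u'}g$. Fix a subgroup $U\subset I_J$.

\begin{proposition}\label{model}
(1) If $C$ is gated, the components of $\CE(C)^U$ are contractible, and they are the nonempty fibers of $(u,g)\mapsto\rho_C(g)$.

(2) Up to homotopy, $\CE([\le w])^U$ arises from $\CE([<w])^U$ by attaching cells of dimension $\ell(w)-\ell(x)$. No cells are attached if $w\notin\CA$. In particular, $\CE(C\cap\CA)^U\to\CE(C)^U$ is a homotopy equivalence.
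\end{proposition}

\begin{proof}
For a $U$-fixed point $g=iy\in I_JW^+$, put
$$A_g=\{u\in C;\ \Phi_uy\le y\},\qquad B_g=\{u\in C;\ \Phi_uy<y\}.$$
If $A_g$ is nonempty, it has the least element $y\i\tr\phi y$. Filter $\CE(C)^U$ by $\ell(g)$. A chain is determined by its least element and its image in $C$. So the $n$-th stage arises from the previous one by attaching $A_g$ along $B_g$, via $u\mapsto(u,\rho_ug)$, for each $g$ of length $n$.

(1) If $\Phi_Cy\not\le y$, then $A_g$ is empty. If $\Phi_Cy=y$, then $B_g$ is empty, and we add a contractible component on which $\rho_C=g$. If $\Phi_Cy<y$, the maps $u\mapsto\Phi_uy$ and $z\mapsto z\i\tr\phi y$ form an order-reversing Galois connection between $B_g$ and $\{z;\ \Phi_Cy\le z<y\}$. So $B_g$ is contractible and the homotopy type does not change. As $\rho_C$ is constant on components, (1) follows.

(2) Take $C=[\le w]$ and suppose $A_g\neq\emptyset$. Relative to $\CE([<w])^U$, the cone $A_g$ is attached along the union $E$ of the complexes $B_g$ and $A_g\setminus\{w\}$. Let
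$$R=\{(z,u)<(y,w);\ \phi y\le z*u\}\subset W\times W .$$
Its subposets $\{z<y\}$ and $\{u<w\}$ and their intersection project onto $B_g$, $A_g\setminus\{w\}$ and $B_g\setminus\{w\}$. In each case the preimage of $[\le u]$ retracts onto the fiber over $u$, which has a least element. By Quillen's fiber lemma \cite{Qu}, $E\simeq R$.

For a word $\mathbf q$ with Demazure product $\ge z$, the subword complex $\Delta(\mathbf q,z)$ consists of the sets of letters after whose deletion the Demazure product is still $\ge z$. It is a sphere of dimension $|\mathbf q|-\ell(z)-1$ if the Demazure product of $\mathbf q$ equals $z$, and a ball otherwise \cite[\S3]{KM}. Choose reduced words $\mathbf y$ and $\mathbf w$. Taking the Demazure products of what remains of the two words maps the nonempty faces of $\Delta(\mathbf{yw},\phi y)$ to $R$. The preimage of $R_{\ge(z,u)}$ is the join of $\Delta(\mathbf y,z)$ and $\Delta(\mathbf w,u)$, one of which is a ball. Hence $R\simeq\Delta(\mathbf{yw},\phi y)$.

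So $E$ is contractible unless $y*w=\phi y$, when it is a sphere of dimension $\ell(w)-\ell(x)-1$. In that case $y*w*\cdots*\s^{n-1}(w)=\phi^ny$ for all $n$, and $w\in\CA$.
\end{proof}

\subsection{} To compare $\CE$ with $\CN$ we need a version of the flow that is compatible with moves. Choose a power $T$ of $\phi$ that acts on $W$ as left multiplication by a translation. This translation is central in $W_M$. On $\FL$, the map $T$ commutes with $J$ and preserves each $X_w$.

Write $y\preceq z$ if $T^ky\le T^kz$ for $k\gg0$. This is a form of the semi-infinite order. On $I_JW$, put $g\blacktriangleleft w=T^{-k}(T^kg\tl w)$ for $k\gg0$. Thus $z\blacktriangleleft w$ is the least element of $z[\le w]$ for $\preceq$. Since $\phi$ preserves $\preceq$, we have $\phi(g\blacktriangleleft w)=\phi g\blacktriangleleft\s(w)$. Set $\Psi_u(g)=\phi g\blacktriangleleft u\i$. This map is monotone on $W$ for $\preceq$.

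\begin{lemma}\label{sink}
For every piece $(u,Z)$ there is a point $o_Z\in Z\cap I_JW$ such that $\Psi_u^ng=o_Z$ for each $g\in Z\cap I_JW$ and $n\gg0$.
\end{lemma}

\begin{proof}
We first show that the statement is invariant under a move $(u,Z)<(u',Z')$. Put $e(g)=g\blacktriangleleft s$. If $iy\in Z'$, then one of $iy$ and $iys$ lies in $Z$ by \S\ref{pieces}(a), and $\Psi_{u'}$ takes the same value on both. So we need only compare the two flows on points of $Z$.

If $u'=su$, then $\Psi_u=\Psi_ue$ and $\Psi_{u'}=e\Psi_u$. So $\Psi_{u'}^n=e\Psi_u^n$ and $\Psi_u^{n+1}=\Psi_u\Psi_{u'}^n$, and the limits correspond by $o_{Z'}=e(o_Z)$. If $u'=u\s(s)$, then $\Psi_u=e\Psi_u$ and $\Psi_{u'}=\Psi_ue$. For $y\in W\cap X_{\le u}$ we get $\Psi_uy\preceq ey\preceq y$, hence $\Psi_u^{n+1}y\preceq\Psi_{u'}^ny\preceq\Psi_u^ny$. So the limits agree.

Now let $u=vx'$ be standard. By \S\ref{J}(a), $Z$ meets $I_JW$. Let $g$ be a point of the intersection. Applying $I_J$ and $T$, we may assume that $g\in W$ and that all elements in question lie in $W^+$. Let $y$ be minimal in $gW_L$. Then $\phi y$ is minimal in $yx'W_{\s(L)}$ and has length $\ell(y)+\ell(x')$. So $\phi y=yx'$, and
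$$\Psi_u(ya)=y\,(\t'(a)\tl v\i)\qquad(a\in W_L).$$
The iterates of $g$ decrease to a fixed point $ya$. Comparing lengths, we see that $\t'(a)=a$ and that $a$ has no right descent in the support of $v$. So $a=1$. Thus the limit is the point of the residue whose image under $T^k$ has least length for $k\gg0$. It does not depend on $g$.
\end{proof}

For a connected component $Y$ of $X_C$, let $\CN_Y$ be the corresponding component of $\CN(C)$.

\begin{theorem}\label{nerve}
Let $C$ be gated. For every subgroup $U\subset I_J$, the poset $\CN_Y^U$ is empty or contractible. In particular, $Y^{\rm an}$ is contractible.
\end{theorem}

\begin{proof}
Let $u\in\CA$ and $y\in W^+\cap X_{\le u}$. Since $\Psi_uz\preceq\Phi_uz$ for all $z\in W$, we have $\Psi_u^ny\preceq\Phi_u^ny\preceq y$. Applying a large power of $\Psi_u$, we see from Lemma \ref{sink} that $y$ and $\rho_uy$ lie in the same component of $X_{\le u}$. Therefore

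(a) sending $g$ to its component is an order-preserving map $\CE(C\cap\CA)\to\CN(C)$.

Let $Q\subset\CN(C)$ be finite. Only finitely many points $\Psi_{u'}^n(o_Z)$ arise from relations $(u,Z)\le(u',Z')$ in $Q$. After we replace $Q$ by $T^kQ$ with $k\gg0$, they lie in $I_JW^+$, and $\Phi_{u'}=\Psi_{u'}$ on them. Therefore

(b) the map (a) has the order-preserving section $(u,Z)\mapsto(u,o_Z)$ over $T^kQ$.

This section takes $U$-fixed pieces to $U$-fixed points, since $o_Z$ is unique. Now let $Q_0\subset\CN_Y^U$ be finite, and choose a finite connected $Q\subset\CN_Y$ containing it. Then $\rho_C$ is constant on the lift of $T^kQ$. By Proposition \ref{model}, the lift of $T^kQ_0$ lies in a single, contractible, component of $\CE(C\cap\CA)^U$. As $T$ is an automorphism of $\CN(C)^U$, the inclusion of $Q_0$ is null-homotopic.
\end{proof}

The same argument gives the following statement.

(c) If $\ell(u)\ge\ell(x)+3$, the components of $\CN([<u])$ are simply connected.

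Indeed, (a) and (b) hold for any ideal, and Proposition \ref{model} gives the corresponding statement for $\CE([<u])$.

\subsection{} We need the theorem of \cite{HZ}, \cite{Ni2} and \cite{GLX} on $\pi_0$ for arbitrary $G$ and $F$. The flow gives a short proof. From now on $(\mu,b)$ is Hodge-Newton irreducible. Let $K\subset S$ be the type of $\breve K$ and put $C_K=W_K\Adm(\mu)W_K$. This ideal is gated.

\begin{proposition}\label{pi0}
Each connected component of $\FL$ contains at most one component of $X_{C_K}$. In particular, every component of $X_{C_K}$ is $H$-stable.
\end{proposition}

\begin{proof}
Write $C=C_K$. Let $y,y'\in W\cap X_{C\cap\CA}$ with $y'^{-1}y\in W_a$. Choose a dominant $\l_0$ in the coroot lattice with $y'^{-1}y\in\Adm(\l_0)$. Since all $c_i>0$, for $n$ large and divisible \S\ref{adm}(a) gives
$$y'^{-1}\phi^n(y)\in\Adm(n\nu+\l_0)\subset\Adm(n\mu^\diamond)=\Adm(\mu)\cdots\s^{n-1}\Adm(\mu).$$
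So there is a sequence $y=y_0,\dots,y_n=y'$ with $y_i\in\phi(y_{i-1})C\i$. After applying a power of $T$, it lies in $W^+$. Then $\Phi_C^ny\le y'$, so $\rho_Cy\le\rho_Cy'$. By symmetry equality holds. By Proposition \ref{model} and the proof of Theorem \ref{nerve}, $y$ and $y'$ lie in the same component.

By \S\ref{adm}(c) and \S\ref{J}(a), $X_{\Adm(\mu)\cap\CA}$ contains a point of $W^M$. Its right translates by $\Omega^\s$ are $I_J$-fixed points of $X_{\Adm(\mu)\cap\CA}$, one in each component of $\FL$ that meets $X_C$. Every component of $X_C$ contains a point of $I_JW\cap X_{C\cap\CA}$ by Lemma \ref{sink}. So it contains one of these translates.
\end{proof}

\section{Second reduction theorem}\label{s5}

In this section $Y$ is a connected component of $X_{C_K}$.

\subsection{}\label{fermat} If $O$ is the type of a parahoric subgroup of rank one, then $W_O$ is of type $A_1^d$ or $A_2^d$. In the first case $\bDL_s$ is a line for $s\in O$. The second case is that of Fermat type, and $\bDL_s$ is the Fermat curve of degree $q^d+1$, where $q$ is the size of the residue field of $F$.

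In the second case fix adjacent $s,s'\in O$, so that $s'=\t^d(s)$. For $v\in W_O$, let $N(v)$ be the $\<s,s'\>$-component of $v*\t(v)*\cdots*\t^{d-1}(v)$. We call $v$ \emph{full} if $N(v)=ss's$. The moves $a*z\sim z*\t(a)$ collect the components of $v$, so that $v\sim N(v)$. They also give $ss'\sim s'$ and $s's\sim s$. Hence

(a) if $v$ is full, $\bDL_v$ is equivalent to the flag variety of $GL_3$; if $v\ne1$ is not full, it is equivalent to the Fermat curve.

In particular moves preserve fullness. In type $A_1^d$, the same moves turn any $v\ne1$ into a simple reflection.

A \emph{Fermat piece} is a piece $(u,\Gamma)$ of height $1$ whose stabilizer is of Fermat type. It reaches a standard piece by length-preserving steps $sz\leftrightarrow z\s(s)$. Under such a step the open strata are universally homeomorphic over $\FL_s$ \cite[Proposition 4.2]{He1}. Also $X_{<u}$ is discrete, because its nonempty strata have $\gamma=\ell$ and so belong to straight elements. Thus $\Gamma$ is an irreducible curve, on which the pro-$p$ radical of its stabilizer acts trivially.

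\begin{proposition}\label{gen}
A covering of $Y$ that is constant on every Fermat piece is constant.
\end{proposition}

\begin{proof}
A covering that is constant on all pieces is given by a local system on $\CN_Y$, by Theorem \ref{red1}. It is then constant by Theorem \ref{nerve}. So it suffices to show that a covering of a piece $(u,Z)$ is constant if it is constant on the Fermat pieces below it. By \S\ref{pieces}(a), this assertion is invariant under moves. We use induction on the height. We may assume that $u=vx'$ is standard, of minimal length in its class, and cannot be shortened by moves. The case $\ell(v)\le1$ is clear. For $\ell(v)\ge2$ we use:

(b) If $Z'\subsetneq Z$ is closed with affine complement, then $Z'$ is connected, and a covering that is constant on $Z'$ is constant.

Indeed, $Z=\bDL_v$ is normal. So a connected covering is finite and irreducible, and the preimage of $Z'$ in it is connected \cite[II.6.2]{Ha}.

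Let $\ell(v)\ge3$. By induction and (c) after Theorem \ref{nerve}, the covering is constant on the components of $Z\cap X_{<u}$. The complement $\DL_v$ is affine \cite{BR2}, and (b) applies.

Let $\ell(v)=2$. By the discussion above, the two letters lie in different orbits, so $v$ is a Coxeter element in rank two. The boundary of $\DL_v$ is a union of curves. Their incidence graph, with the rational points as edges, is the spherical building, a generalized $m$-gon. Fix a rational Borel subgroup and let $Z'$ be the complement in $Z$ of its big cell. Coxeter varieties lie in the big cell \cite[\S2]{Lu1}. Apply this to $\DL_v$ and to the boundary curves. Since $Z'$ is connected, it is the union of those boundary curves that contain no rational point of the big cell. These are the vertices at distance $\le m-2$ from the chosen edge. They span a tree, as the girth is $2m$. So the covering is constant on $Z'$, and (b) applies.
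\end{proof}

\subsection{} Let $P\subset H$ be a parahoric subgroup of Fermat type $O$, with pro-$p$ radical $U$. We call a $P$-stable piece $(u,Z)$ \emph{filled} if $Z^U$ is simply connected.

\begin{lemma}\label{dich}
Let $(u,Z)$ be a $P$-stable piece.

(1) There is a $P$-stable Fermat piece below it.

(2) If it is not filled, then $\Gamma\to Z^U$ is an equivalence for every such Fermat piece $\Gamma$.

(3) If it is filled and lies in the neutral component of $\FL$, then there is $y\in W_a$ such that $y\i ss's\,\phi(y)$ is $\le u$ and has length $\ell(x)+3$.
\end{lemma}

\begin{proof}
By Lemma \ref{line} and \S\ref{pieces}(a), statements (1) and (2) are invariant under moves. So let $u=vx'$ be standard. Then $P$ defines a rational parabolic subgroup $Q$ of the reductive quotient, and we identify $O$ with its type. The Borel subgroups fixed by $U$ are those contained in $Q$. (The rational points span the first graded quotient of the unipotent radical of $Q$, so a fixed Borel subgroup contains all roots of this quotient.) Hence $Z^U=\bDL_{v_O}$, where $v_O\ne1$ is the largest element of $[\le v]\cap W_O$. This is again a piece. Moves take $v_O$ to a simple reflection or to $ss's$, and (1) and (2) follow.

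In the filled case, transport the piece of $ss's\,x'$ back below the original piece by \S\ref{pieces}(a). The length never drops, since a piece of height $\le2$ is not filled. So every step is a $\s$-conjugation by an element of $W_a$. By \S\ref{J}(a), the standard piece contains a point $hy$ of $X_{x'}$ with $h\in H$ and $y\in W^M$, and $y\in W_a$ by assumption. Conjugation by $y$ is the above identification of types. This gives (3).
\end{proof}

\begin{lemma}\label{acyclic}
The poset $\CN_Y^P$ is acyclic. In particular it is nonempty and connected.
\end{lemma}

\begin{proof}
A facet fixed by $U$ is not strictly separated from the facet of $P$ by any wall. So a parahoric subgroup containing $U$ contains one of the Iwahori subgroups $I_1,\dots,I_r$ of $P$. Any two of these generate $P$. Thus $\CN_Y^U$ is the union of the complexes $\CN_Y^{I_j}$, and any two of them meet in $\CN_Y^P$. They are nonempty because $Y$ is $H$-stable. By Theorem \ref{nerve} they are contractible, and so is their union. Since $r\ge2$, the Mayer-Vietoris sequence gives the result.
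\end{proof}

\begin{theorem}\label{red2}
(1) Suppose that for every $P$ of Fermat type, some $P$-stable Fermat piece lies in a simply connected closed subscheme of $Y$. Then $Y$ is simply connected.

(2) Suppose that for some $P$ of Fermat type no piece in $\CN_Y^P$ is filled. Then $Y$ is not simply connected.
\end{theorem}

\begin{proof}
(1) Let $(u,Z)\in\CN_Y^P$, and let $\Gamma$ be a $P$-stable Fermat piece below it. By Lemma \ref{dich}, a covering of $Y$ is constant on $Z^U$ if and only if it is constant on $\Gamma$. So this property propagates through the connected poset $\CN_Y^P$. Now apply Proposition \ref{gen}.

(2) Fix a prime $l\ne p$. For a projective scheme let $H_1$ be the dual of $H^1(-,\bar{\mathbb Q}_l)$, and extend this by direct limits. We show that $H_1(Y)\ne0$. Then $Y$ carries a nontrivial $\mathbb Q_l/\mathbb Z_l$-torsor.

The space $H_1$ of the Fermat curve is the irreducible cuspidal unipotent representation $\theta$ of $P$ \cite{Lu1}. By Lemma \ref{dich}, $Z\mapsto H_1(Z^U)$ is a local system on $\CN_Y^P$ with fiber $\theta$. Its monodromy is scalar, hence trivial by Lemma \ref{acyclic}. Fix a trivialization. Extend it $H$-equivariantly, and by zero on Fermat pieces of other types. We obtain a surjection
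$$f:\bigoplus_\Gamma H_1(\Gamma)\longrightarrow\Theta=\text{c-}\Ind_P^H\theta ,$$
where $\Gamma$ runs over the Fermat pieces in $Y$. It suffices to show that $f$ maps the kernel $R$ of $\bigoplus H_1(\Gamma)\to H_1(Y)$ to a proper subspace.

For a piece $(u,Z)$ of height $h$ we have $H^j_c(Z\cap X_u)=0$ for $j<h$. For $u$ of minimal length this holds because the stratum is smooth and affine of dimension $h$. In general it follows from \cite[Proposition 4.2]{He1}: if $\ell(sz\s(s))=\ell(z)+2$, then $X_{sz\s(s)}$ is the union of an $\mathbb A^1$-bundle over $X_z$ and a $\mathbb G_m$-bundle over $X_{sz}$. Let $Y_1$ be the union of the pieces of height $\le1$. By this vanishing and Theorem \ref{red1}, the kernel of $H_1(Y_1)\to H_1(Y)$ is spanned by the kernels of $H_1(Z\cap Y_1)\to H_1(Z)$ for $Z$ of height $2$. Now $Y_1$ is glued along a discrete set from Fermat pieces and simply connected pieces. So $\bigoplus H_1(\Gamma)$ is the part of $H_1(Y_1)$ of odd Frobenius weight. Therefore

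(a) $R$ is spanned by the kernels $R_Z$ of $\bigoplus_{\Gamma\subset Z}H_1(\Gamma)\to H_1(Z)$ for $Z$ of height $2$.

Suppose that $f(R_Z)\ne0$. After translation, the stabilizer $P'$ of $Z$ contains $P$. If $P'=P$, then $H_1(Z)=H_1(Z^U)$, and $f(R_Z)=0$ by construction. So $P'$ has rank two, and $Z$ is equivariantly equivalent to $\bDL_v$ for a Coxeter element $v$. The Fermat pieces of type $O$ map to $H_1(Z)$ through $f$ and $\Ind_P^{P'}\theta$, which is a sum of two distinct irreducible representations. There are two cases.

If the two orbits in the type of $P'$ commute, then $\bDL_v$ is a product of two curves, and $f(R_Z)\subset\theta\boxtimes\mathrm{St}$. Otherwise $P'$ is of type ${}^2A_4$, and $f(R_Z)$ is a quotient of the dual of the weight one part of $H^2_c(\DL_v)$. That part is irreducible and independent of $v$ \cite[\S\S6--7]{Lu1}. In both cases there is a primitive idempotent $e_{P'}\in\End_{P'}(\Ind_P^{P'}\theta)$, depending only on $P'$, whose image contains $f(R_Z)$. Thus $f(R)\subset\sum_{P'}e_{P'}\Theta$.

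By \cite[Theorem 7.12]{Mo} and \cite[\S1]{Lu2}, $\mathcal H=\End_H(\Theta)$ is an Iwahori-Hecke algebra. Its Coxeter group is the normalizer of the reflection of $P$ in the affine Weyl group of $H$, modulo that reflection. Its simple generators are indexed by the $P'\supset P$ of rank two, and generate the subalgebras $\End_{P'}(\Ind_P^{P'}\theta)$. For each generator, choose the eigenvalue for which $e_{P'}$ vanishes. These choices satisfy the braid relations of even length automatically. In the Coxeter diagram of $H$, the node of $P$ carries only double or infinite bonds. A finite subdiagram of rank three in which it is not isolated has type $B_3$ or $B_2\times A_1$, and gives a relation of length $4$ or $2$. So a relation of odd length involves two nodes that commute with the node of $P$. There our choices are realized by $\theta\boxtimes1$.

Hence some character of $\mathcal H$ kills all $e_{P'}$, and $\sum e_{P'}\mathcal H\ne\mathcal H$. As $\Theta$ is projective, $\sum e_{P'}\Theta\ne\Theta$.
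\end{proof}

\section{Simple connectedness for nonexceptional pairs}\label{s6}

\subsection{} Let $P$ be of Fermat type $O$, belonging to the factor $D$. By Lemmas \ref{dich} and \ref{acyclic}, it stabilizes a standard Fermat piece. Replacing $x$ by the straight element of that piece, we may assume that $P$ is standard, $O\subset S$, and $x$ is minimal in $W_Ox$.

\begin{lemma}\label{kill}
Suppose that $v\phi(y)\le y*w$ for some full $v\in W_O$, some $y\in W^M\cap W^+$ and some $w\in\Adm(\mu)$. Then the hypothesis of Theorem \ref{red2}(1) holds for $P$ and every $Y$.
\end{lemma}

\begin{proof}
Choose $v$ and $y$ with $\ell(y)$ minimal. Write $v\phi(y)\tl w\i=ay'\le y$, with $a\in W_O$ and $y'$ minimal in $W_Oy'$. Then $a$ is a prefix of $v$, say $v=av'$, and $v'\phi(y)\le y'*w$. So $\Phi_wy\le y'$. The element $\Phi_wy$ lies in $W^M\cap W^+$, and $ay'\le v\Phi_wy$. Hence $y'=\Phi_wy$. Also $\phi(ay')\le x*\s(y)=\phi y$. Therefore
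$$(v'*\t(a))\,\phi(y')=v'*\phi(ay')\le v'\phi(y)\le y'*w .$$
As $v'*\t(a)$ is full, minimality gives $y'=y$ and $a=1$.

By monotonicity, $v_1\phi(y)\tl w\i=y$ for all $v_1\le v$. So $u_1=y\i v_1\phi(y)$ is $\le w$ and has length $\ell(x)+\ell(v_1)$. Iterating $y*u_1\le w_O*x*\s(y)$ shows that $u_1\in\CA$. The embedding $M/I_M\to\FL$, $m\mapsto my$, sends $\DL_{v_1}$ into $X_{u_1}$, because $I_M$ fixes $y$ and $\phi y$. The image of $\bDL_v$ is thus a simply connected closed subscheme of $X_{\Adm(\mu)}$. For a simple reflection $v_1\le v$, the image of $\bDL_{v_1}$ is a $P$-stable curve in a piece of height $1$, so it is a Fermat piece. Right multiplication by $\Omega^\s$ carries this configuration into every $Y$.
\end{proof}

For the simple roots $\alpha_i$ outside $M$, choose integers $n_i\ge0$ with $\sum_{i\in\bo}n_i=\lfloor c_\bo\rfloor$ for each orbit $\bo$. The coweight $\mu'=\mu-\sum n_i\alpha_i^\vee$ is $M$-dominant. Let $\omega$ be the element of $\Omega_M\cap t^{\mu'}W_{M,a}$.

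\begin{lemma}\label{levi}
If $v\omega\in\Adm^M(\mu')$ for a full $v\in W_O$, the hypothesis of Lemma \ref{kill} holds.
\end{lemma}

\begin{proof}
Put $x_1=\omega\i x$. Then $x_1\s$ preserves the base alcove of $M$, and $x_1$ has trivial Kottwitz point. Its Newton point is the average of $\nu-\mu'^\diamond$ over the Weyl group of $M$, which is $\le0$. Let $t^\l$ be a large power of $T$. Then $\l+\mu'$ is dominant, and the Newton point of $t^\l x_1$ is dominant, is $\le\l$, and has centralizer $M$. The class of $t^\l x_1$ is straight \cite[Proposition 3.2]{HN1}. By \S\ref{adm}(c) and the argument for \S\ref{J}(a), there is $y\in W^M$ with $y\i t^\l x_1\s(y)\in\Adm(\l)$.

Choose a $W_M$-conjugate $t^{\mu''}=v'\omega$ of $t^{\mu'}$ with $v\le v'$ in $W_{M,a}$. Multiplying on the left by $y\i t^{\l+\mu''}y\in\Adm(\l+\mu)$, we get
$$y\i t^{2\l}v'\phi(y)\in\Adm(2\l+\mu)=\Adm(2\l)\Adm(\mu).$$
So there is $w\in\Adm(\mu)$ such that $y\in t^{2\l}z\Adm(2\l)\i$, where $z=v'\phi(y)w\i$. Replacing $y$ by $T^ky$, we may assume that $y,z\in W^+$. The set $t^{2\l}z\Adm(2\l)\i$ also contains $z$, which has the least possible length $\ell(t^{2\l}z)-\ell(t^{2\l})$. By Proposition \ref{gated}, $z\le y$. Since $\phi y\in W^M$, we conclude that $v\phi(y)\le v'\phi(y)=zw\le y*w$.
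\end{proof}

A power of $\t$ reverses a simple edge in the affine diagram of each component of $D$. So these components have type $A_{m-1}$ with $m\ge3$, or $C_m$ or $D_m$ with $m$ odd.

\begin{lemma}\label{full}
A full $v$ as in Lemma \ref{levi} exists, unless $\mu'|_D$ is zero or is the fundamental coweight of a single end node in type $A$.
\end{lemma}

\begin{proof}
We work in one component, with adjacent $s,s'\in O$. Let $\eta\ne0$ be a coweight, with length zero part $\omega$.

In types $C_m$ and $D_m$ (other than $D_3$), we claim that $ss's\,\omega\in\Adm(\eta)$. The vertices $e,e'$ opposite to the walls of $s,s'$ have distance $\frac12$ in the standard coordinates. If $t^\eta\omega\i\not\ge ss's$, then in a reduced word all letters $s$ precede all letters $s'$, or conversely. In the first case $|\eta+\omega\i e-e'|=\frac12$, and the second is symmetric. If $\omega$ exchanges $e$ and $e'$, this says $|\eta|=\frac12$, which is impossible. Otherwise $\eta$ has integral coordinates, and it forces $\eta=\pm2(e-e')$. This fails for some conjugate of $\eta$.

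In type $A_{m-1}$, the set $\Adm(\omega_k^\vee)\omega\i$ consists of the affine permutations $g$ with $-k\le g(i)-i\le m-k$ \cite{KR}. So it contains $ss'$ or $s's$, and it contains $ss's$ if $2\le k\le m-2$. The Demazure product of two elements of length $2$ in $\<s,s'\>$ is $ss's$. By \S\ref{adm}(a) and the definition of $N$, we therefore find a full $v$ whenever $\mu'|_D$ is a sum of at least two fundamental coweights, in the same component or not.
\end{proof}

\subsection{}\label{num} We now examine the numbers $c_\bo$. Here we take $x\in t^\mu W_a$. Let $\Sigma_0$ be an irreducible component of $\Sigma$ that meets $D$, and $d$ the size of its $\s_0$-orbit. Let $\bar\s$, $\bar\phi$, $\bar\mu$, $\bar\nu$ be the projections of $\s^d$, $\phi^d$, $\sum_{i<d}\s_0^i\mu$, $d\nu$ to the corresponding factor $V_0$ of $V$. In type $A$, an edge can only be reversed by an outer automorphism. It follows that $D_0=D\cap\Sigma_0$ is connected and that $D_0\subset\Sigma_0$ is one of
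$$A_{m-1}\subset{}^2A_{n-1},\quad A_3,A_5\subset{}^2E_6,\quad C_m\subset C_n,F_4,\quad D_m\subset D_n,E_6,E_7,E_8 .$$
We count $A_3\subset{}^2D_n$ as $D_3\subset D_n$.

Take a special vertex as origin. Then $\bar\phi(0)\equiv\bar\mu+\bar\s(0)$ modulo coroots. For an orbit $\bo$ outside $M$, let $\varpi$ be the sum of the fundamental weights of $\bo\cap\Sigma_0$. The linear part of $\bar\phi$ fixes $\varpi$, so $\<\varpi,\bar\nu\>=\<\varpi,\bar\phi(0)\>$. Hence
$$c_\bo=\<\varpi,\bar\mu-\bar\nu\>\equiv-\<\varpi,\bar\s(0)\>\pmod{\mathbb Z}.$$
We record the consequences for the orbits adjacent to $D$.

(a) In types ${}^2A_{n-1}$, ${}^2E_6$, $F_4$ and $E_8$, all these $c_\bo$ are integers. In type $E_7$ at least one of them is, since node $1$ or node $6$ (in Bourbaki's numbering) is adjacent to $D_0$.

(b) In types $C_n$ and $D_n$, Fermat type implies that $m$ is odd and that $\bar\phi(0)$ has coordinates in $\frac12+\mathbb Z$. So if $c_\bo\notin\mathbb Z$, then $c_\bo\in\frac12+\mathbb Z$, the coordinates of $\bar\s(0)$ lie in $\frac12+\mathbb Z$, those of $\bar\mu$ lie in $\mathbb Z$, and $n-m$ is odd.

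\begin{proposition}\label{nonexc}
If $(\mu,b)$ is not exceptional, every component of $X_{C_K}$ is simply connected.
\end{proposition}

\begin{proof}
By Theorem \ref{red2} and the three lemmas, it suffices to exclude the two cases in Lemma \ref{full}. If $\mu'|_D=0$, then (E2) holds. Suppose that $\mu'|_D$ is the coweight of an end node in type $A$. If $\Sigma_0$ is of type $A$, then (E1) or (E2) holds by (a). Otherwise $\Sigma_0$ is ${}^2E_6$ or ${}^2D_n$, and the orbit outside $D$ adjacent to the middle node has $0<c_\bo<1$. In type ${}^2E_6$ this contradicts (a). In type ${}^2D_n$ it contradicts (b), because $\bar\mu$ then restricts to a half-spin coweight of $D_3$.
\end{proof}

\section{The exceptional pairs}\label{s7}

\begin{proposition}\label{exc}
If $(\mu,b)$ is exceptional, the components of $X_{\Adm(\mu)}$ are not simply connected.
\end{proposition}

\begin{proof}
The components are permuted transitively by $\Omega^\s$. Each is a product of components attached to the simple factors of $G_{\rm ad}$, as in \cite[\S4.2 and \S6.1]{HZ}. So let $G$ be adjoint and $F$-simple, and use the notation of \S\ref{num}. By Theorem \ref{red2}(2) and Lemma \ref{dich}(3), it suffices to find an edge $\{s,s'\}$ reversed by $\bar\phi$ such that no element
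$$u=y\i ss's\,\phi(y),\qquad y\in W_a,\quad \ell(u)=\ell(x)+3,$$
is admissible. For such an admissible $u$, the map $(u\s)^d$ acts on $V_0$ as $\bar u\bar\s=y\i(ss's\,\bar\phi)y$, with $\bar u\in\Adm(\bar\mu)$. By \S\ref{num}(a), $\Sigma_0$ is of type $A$, $C$ or $D$, or else $D_0\subset\Sigma_0$ is $D_5\subset E_6$.

\emph{The classical types.} Let $\|\cdot\|$ be the sum of the absolute values of the coordinates on $\mathbb R^n$. Let $g$ be an affine signed permutation preserving $\mathbb Z^n$, with Newton point $\nu_g$. Call a coordinate \emph{odd} for $g$ if $g(z)_i=k-z_i$ with $k$ odd. Adding up along the cycles of $g$, we get
$$\|g(z)-z\|\ge\|\nu_g\|+\#\{\text{odd coordinates}\}\qquad(z\in\mathbb Z^n).$$
We will choose coordinates in which all our maps are of this kind and the following hold.

(a) $\|\bar\mu\|=\|\bar\nu\|+1$, and $\bar\s$ fixes a point $e\in\mathbb Z^n$ of the closed base alcove.

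(b) For some reversed edge, $ss's\,\bar\phi$ has three odd coordinates.

As $ss's\,\bar\phi$ has Newton point $\bar\nu$, we then get $\|\bar ue-e\|\ge\|\bar\nu\|+3>\|\bar\mu\|$. This contradicts \S\ref{adm}(b).

In types $C_n$ and $D_n$, take twice the standard coordinates. By \S\ref{num}(b), $c_\bo=\frac12$, $n$ is even and $\bar\s$ reverses the affine diagram. This gives (a), with $e$ the middle vertex. On the three middle coordinates of $D_0$, the map $\bar\phi$ is $(z_{i-1},z_i,z_{i+1})\mapsto(1-z_{i+1},1-z_i,1-z_{i-1})$; for $D_3$ this holds after a possible change of sign of the last coordinate. Since $ss's$ exchanges $z_{i-1}$ and $z_{i+1}$, we get (b).

In type $A_{n-1}$, lift to $GL_n$. Lift $\bar\mu$ to a signed unit vector in case (E1), and so that it vanishes on the $m$ coordinates of $D_0$ in case (E2). Then $\|\bar\mu\|=\|\bar\nu\|+1$. Lift $\bar\s$, and lift $\bar\phi$ inside $t^{\bar\mu}W_a\bar\s$. Extend the coordinates of $D_0$ by $z_{i+m}=z_i-1$. On them $\bar\phi(z)_i=k-z_{h-i}$ for some integers $k,h$. The reversed edges correspond to the indices $i$ with $2i\equiv h\bmod m$. If $m$ is even and such indices exist, there are two, and exactly one is an odd coordinate. The same description applies to $\bar\s$ on all $n$ coordinates.

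The parity $\epsilon(g)$ of $\|g(z)-z\|$ is independent of $z\in\mathbb Z^n$ and additive in $g$. So $\epsilon(\bar\phi)\equiv\|\bar\mu\|+\epsilon(\bar\s)$. On the other hand, $\epsilon(\bar\phi)$ is congruent to $\|\bar\nu\|$ plus the number of odd coordinates. This number is therefore congruent to $1+\epsilon(\bar\s)$. If $n$ is even, so is $m$, and we get $\epsilon(\bar\s)=0$. Then $\bar\s$ reverses no edge and so fixes a vertex. If $n$ is odd, it fixes a vertex in any case. Now choose the lift of $\bar\s$ so that it fixes a lift $e\in\mathbb Z^n$ of any given fixed vertex. Then (a) holds, and $\bar\phi$ has an odd coordinate $i$. For the corresponding edge, $ss's$ exchanges $z_{i-1}$ and $z_{i+1}$, and (b) follows.

\emph{Type $E_6$.} Here $\s_0^d$ is trivial, so the order of the linear part of $\bar\s$ divides $3$. We may assume that node $1$ is the one outside $D_0$. Its coefficient $c=c_\bo$ is $\frac13$ or $\frac23$. The weight $\varpi$ identifies the quotient of the coweight lattice by the coroots of $D_0$ with $\frac13\mathbb Z$. This group maps onto the fundamental group $\mathbb Z/4$ of $D_5$, and $\bar\phi$ reverses an edge only if $\bar\phi(0)$ maps to a generator. As $\bar\mu\in\mathbb Z\omega_1^\vee$, we have $\<\varpi,\bar\phi(0)\>\in\frac43\mathbb Z-c$. So $c=\frac13$ and $\bar\mu-\bar\nu=\frac14\omega_1^\vee$.

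It follows that $\ell(t^\mu)-\ell(x)=\frac14\<2\rho,\omega_1^\vee\>=4$. Thus $u$ is covered by a translation in the Bruhat order, and its linear part is a reflection. So is that of $\bar u$. Therefore $-1$ has multiplicity at most one as an eigenvalue of the linear part of $\bar u\bar\s$. But the linear part of $ss's\,\bar\phi$ is $-1$ on the plane spanned by the coroots of $s$ and $s'$. This is a contradiction.
\end{proof}

\section{From Iwahori level to parahoric level}

The scheme $X_{C_K}$ is the preimage of $X(\mu,b)_K$ in $\FL$. By \S\ref{equiv}(b), the projection $X_{C_K}\to X(\mu,b)_K$ is an equivalence.

\subsection{Proof of Theorems \ref{main} and \ref{contr}} Theorem \ref{contr} follows from Theorem \ref{nerve}, which makes no assumption on $(\mu,b)$, applied to the gated ideals $C_K$ and $[\le w]$. Theorem \ref{main} follows from Propositions \ref{nonexc} and \ref{exc}. \qed

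\subsection{Proof of Theorem \ref{basic}} The pair $(\mu,b)$ is Hodge-Newton irreducible, and (E2) cannot hold. By Theorem \ref{main}, we may assume that $\Sigma$, $\s_0$ and $\mu$ are as in the statement. Take $x\in\Omega\cap t^\mu W_a$. The group $J$ permutes the components transitively, so we consider the neutral one.

Suppose that $\breve K$ fixes a $\s$-stable special vertex. Use it as the point $e$ in the proof of Proposition \ref{exc}. The parity argument there produces a reversed edge satisfying (b). For $u\in C_K$ we have $\bar u\in W_K\Adm(\bar\mu)$, since $W_K$ commutes with admissible sets. As $W_K$ fixes $e$, we still have $\|\bar ue-e\|\le\|\bar\mu\|$. So the component is not simply connected.

Suppose that there is no such vertex. Number the simple reflections $s_i$, $i\in\mathbb Z/n$, of the component that supports $\mu$ so that $xs_ix\i=s_{i+1}$. Then $\t^d$ reverses $\{s_i,s_{i+1}\}$ exactly when $\s^d$ fixes $s_i$. In that case $s_i\in K$ by assumption. We have $s_{i+1}s_ix\in\Adm(\mu)$ by the description in the proof of Lemma \ref{full}, so $s_is_{i+1}s_ix\in C_K$. The corresponding piece through the base point is a flag variety containing a Fermat piece. Theorem \ref{red2}(1) shows that the component is simply connected. \qed

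\end{document}
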